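# The Kneser–Tits problem and $\mathcal R$-equivalence over function fields of $p$-adic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be the function field of a curve over a $p$-adic field. Let $G$ be an absolutely almost simple simply connected $K$-group with root system $\Phi$, and assume that $p$ does not divide $|\mathrm{Aut}(\Phi)|$. We prove that $G(K)/\mathcal R=1$. The group may be of any type and may be anisotropic, and nothing is assumed about the reduction of $G$ or of the curve. In particular, the Kneser–Tits problem over $K$ has a positive answer for these $p$, and the $\mathcal R$-equivalence class groups of reductive $K$-groups are abelian.

## 1. Introduction

Let $G$ be an absolutely almost simple simply connected group over an infinite field $F$. Denote by $G(F)^+$ the subgroup generated by the $F$-points of the unipotent radicals of parabolic subgroups. For isotropic $G$, the Kneser–Tits problem asks whether the non-stable $K_1$-functor, or Whitehead group,
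$$K_1^G(F)=G(F)/G(F)^+$$
is trivial. By [Gi09, Théorème 7.2] this group coincides with Manin's group $G(F)/\mathcal R$. The latter is also meaningful for anisotropic groups, where much less is known. Even its commutativity is open [CT22, Problème 7.1].

The Whitehead group is trivial over local and global fields, and over fields of cohomological dimension at most $2$ [Gi09, Če]. Platonov's counterexamples exist over $k(x,y)$ with $k$ a $p$-adic field, in dimension $4$. In dimension $3$, Suslin [Su] conjectured that $SK_1$ of every central simple algebra vanishes, and one can ask the same about $G(F)/\mathcal R$ for every $G$.

Function fields of $p$-adic curves are a basic test case in dimension $3$. Over them, Bhaskhar [Bh] treated $SK_1$ for algebras of prime exponent, under tameness and roots of unity hypotheses, and Pei [Pe] studied the unitary analogue. For loop groups of any type, Stavrova [St, Theorem 1.4] proved that $G(k(x))/\mathcal R\cong G(k((x)))/\mathcal R$, so that the problem reduces to one place. We allow any curve and any ramification.

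**Theorem 1.1.** *Let $K$ be the function field of a curve over a finite extension $k$ of $\mathbb Q_p$. Let $G$ be an absolutely almost simple simply connected $K$-group with root system $\Phi$. If $p\nmid|\mathrm{Aut}(\Phi)|$, then $G(K)/\mathcal R=1$.*

The hypothesis means $p>n+1$ for $A_n$; $p>n$ for $B_n,C_n,D_n$; $p>3$ for $G_2,F_4$; $p>5$ for $E_6$; and $p>7$ for $E_7,E_8$.

**Theorem 1.2.** *In the setting of Theorem 1.1, assume that $G$ is isotropic. Then $K_1^G(K)=1$, and $G(K)$ is simple modulo its center.*

**Theorem 1.3.** *Let $H$ be a reductive $K$-group such that $p\nmid|\mathrm{Aut}(\Phi)|$ for each irreducible component $\Phi$ of its root system. Then $H(K)/\mathcal R$ is abelian.*

We do not treat the excluded primes, or arbitrary fields of dimension $3$.

The proof takes place on the Berkovich curve of $K$. We multiply $g\in G(K)$ by $\mathcal R$-trivial elements so that it becomes congruent to $1$ on larger and larger sets: the vertices of a skeleton, then its edges (§4.2), then everything outside an open set on which $G$ splits (§4.3). After one more multiplication, the element is $\mathcal R$-trivial in its own maximal torus (§4.4). Patching is thus needed only for tori.

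Several ingredients come from earlier work. Patching is due to Harbater, Hartmann and Krashen [HHK]. It was related to $\mathcal R$-equivalence in [CH+, GP], and we use Mehmeti's form of it [Me]. Lemma 3.1 glues torsors on $\mathbb P^1$, as in work on the Grothendieck–Serre conjecture and in Sawant's lifting theorem [Sa]. The substitution $v\mapsto vw$ in Lemma 4.7 is the diagonal argument of [St, Lemma 4.1].

## 2. Preliminaries

### 2.1. $\mathcal R$-equivalence, tori, and quasi-trivial groups

Reductive groups are connected. For such a group $H$ over an infinite field $F$, we write $RH(F)$ for the subgroup of $\mathcal R$-trivial elements. It is normal and Zariski dense.

A torus $T$ has a flasque resolution $1\to T'\to P\xrightarrow{q}T\to1$, with $P$ quasi-trivial and all terms split by the splitting field of $T$. We use the following facts [CTS].

* Over any extension $F'/F$ one has $RT(F')=q(P(F'))$.
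* If $T_{F'}$ is split by a cyclic extension, then $RT(F')=T(F')$.
* If the degree of the splitting field divides $n$, there is a homomorphism $r:T\to P$ with $qr(t)=t^n$.

Put $N=|\mathrm{Aut}(\Phi)|$. Every $\mathcal R$-class contains a regular semisimple element. Hence, for $G$ semisimple with root system $\Phi$,
$$g^N\in RG(F)\quad\text{for all }g\in G(F).\tag{2.1}$$

A reductive group $H$ is *quasi-trivial* [CT08] if $\pi_1(H)$ is a permutation lattice. Equivalently, $H^{\rm der}$ is simply connected and $H/H^{\rm der}$ is a quasi-trivial torus. Levi subgroups of parabolic subgroups of $H$ are again quasi-trivial, since extensions of permutation lattices split.

### 2.2. Torsors on the projective line

The next statement is standard, and follows from $H^1(\mathbb P^1,\mathcal O)=0$.

**Lemma 2.1.** *Let $H$ be a reductive group over a Noetherian scheme $B$, and consider an $H$-torsor on $\mathbb P^1_B$. The points of $B$ over which it is geometrically trivial form an open set. Over this set, a trivialization along a section of $\mathbb P^1_B\to B$ extends uniquely to a trivialization of the torsor.*

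### 2.3. Analytic curves

Let $\pi$ be a uniformizer of $k$. For a finite extension $K'/K$, let $X_{K'}$ be the Berkovich space of the smooth projective curve with function field $K'$. Put $X=X_K$. We write $\mathcal H(x)$ for the completed residue field and $\mathcal M$ for the sheaf of meromorphic functions.

The germs that are regular at $x$ and satisfy $|f(x)|\le1$ form a Henselian valuation ring $\mathcal V_x$ of the field $\mathcal M_x$. A germ is *small* if it lies in the maximal ideal of $\mathcal V_x$.

We use Runge's theorem in this form: if $f,\phi$ are meromorphic on an affinoid domain $A\subset X_{K'}$ and $\phi$ is invertible in $\mathcal M(A)$, then there is $f'\in K'$ with $(f'-f)/\phi$ small on $A$. Two disjoint non-empty compact sets lie in disjoint affinoid domains, so one may approximate on them independently.

Let $\Xi$ be a finite set of rigid points. We say that $f_n\to f$ *strongly* on a compact set $A$ if $\phi(f_n-f)\to0$ uniformly on $A$ for every $\phi\in K'$ whose poles in $A$ lie in $\Xi$. A rational map defined at $f$ preserves strong convergence to $f$ once $\Xi$ is large enough. We always choose $\Xi$ large enough for the finitely many maps in use.

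**Lemma 2.2.** *Let $k'\subset K'$ be finite over $k$, and let $k''/k'$ be a finite tame extension. Let $A_0,A_1\subset X_{K'}$ be disjoint non-empty compact sets. There are distinct $\chi_n\in K'$ such that $\chi_n\to i$ strongly on $A_i$ for $i=0,1$, and $|\chi_n(x)|\le1$ whenever $k''$ has no $k'$-embedding in $\mathcal H(x)$.*

*Proof.* After enlarging $k''$, we have $k''=k'(\beta)$, where all conjugates $\beta'$ of $\beta$ differ from $\beta$ by roots of unity of order prime to $p$. Set $f(t)=\prod(1-t/\beta')$. By Krasner's lemma, a complete field containing an element $t$ with $|f(t)|<1$ contains a copy of $k''$. Choose $\xi\in K'$ such that $\xi$ is small on $A_1$ and vanishes on $\Xi\cap A_1$, while $\xi^{-1}$ is small on $A_0$ and vanishes on $\Xi\cap A_0$. Take $\chi_n=1/f(\xi^n)$. ∎

**Theorem 2.3** [Me, §§2–3]. *Let $P$ be a quasi-trivial $K$-torus. Every open cover of $X$ has a finite refinement by connected affinoid domains $U_i$ with the following properties. The domains overlap in finitely many points $x$ of type 3, each lying in exactly two domains $U_{i(x)},U_{j(x)}$. Every family $y_x\in P(\mathcal H(x))$ has the form $y_x=y_{i(x)}y_{j(x)}^{-1}$ with $y_i\in P(\mathcal M(U_i))$. Meromorphic functions on the $U_i$ that agree at the points $x$ come from $K$.*

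We also use weak approximation for $\mathcal R$-trivial elements.

**Theorem 2.4** [Sa, Theorem 3]. *Let $G$ be absolutely almost simple and simply connected over an infinite field $F$. For finitely many independent valuations $v$ of $F$, the group $RG(F)$ is dense in $\prod_v RG(F_v)$.*

## 3. $\mathcal R$-trivial elements over general and valued fields

### 3.1. Results over general fields

The next lemma turns a rational family of elements defined over a finite extension into one defined over the ground field.

**Lemma 3.1.** *Let $H$ be a reductive group over a field $F$. Let $F'=F(c)$ be a finite separable extension with $c\ne0$, and let $c=c_1,\dots,c_d$ be the conjugates of $c$. Let $\psi:\mathbb A^n_{F'}\dashrightarrow H_{F'}$ be regular outside $\{f=0\}$, where $f(0)\ne0$ and $\psi(0)=1$. There is a rational $F$-map $\Psi:R_{F'/F}\mathbb A^n\dashrightarrow H$ with the following properties.*

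*(i) In the coordinates $(z_1,\dots,z_d)$ given by the embeddings of $F'$, the map $\Psi$ is regular at $(z,0,\dots,0)$ with value $\psi(z)$, provided that*
$$f(z)\ne0\quad\text{and}\quad f\bigl(zc/(c-c_i)\bigr)\ne0\ \text{ for all }i>1.$$

*(ii) For any homomorphism $q$ from $H$ to a torus, $q\Psi=\mathrm N_{F'/F}(q\psi)$.*

*Proof.* Work over a Galois closure, and let $\psi_i,f_i$ be the conjugates of $\psi,f$. The map
$$\gamma_i(t)=\psi_i\bigl(z_ic_i/(c_i-t)\bigr)$$
equals $1$ at $t=\infty$. It is regular outside the divisor $\mathfrak d_i$ defined by $(c_i-t)^{1+\deg f}f_i(z_ic_i/(c_i-t))$. This divisor is finite and flat over the space of parameters.

Restrict to the parameters for which the $\mathfrak d_i$ are disjoint and avoid $t=0$. Consider the torsor on $\mathbb P^1$ whose sections are the maps $\gamma$, regular outside $\bigcup\mathfrak d_i$, such that $\gamma_i^{-1}\gamma$ is regular along $\mathfrak d_i$ for each $i$. Over the open set of Lemma 2.1 it has a unique section with $\gamma(\infty)=1$. Put $\Psi=\gamma(0)$. By uniqueness $\Psi$ is defined over $F$.

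At a point as in (i), the map $\gamma_1$ is such a section. This proves (i). Finally, $q\gamma=\prod q\gamma_i$, which gives (ii). ∎

We need one case of the norm principle of Gille and Merkurjev [Gi97, Mk], over fields that may be imperfect.

**Corollary 3.2.** *Let $H$ be a quasi-trivial group over an infinite field $F$, and let $q:H\to P=H/H^{\rm der}$. If $F'/F$ is finite separable and $H_{F'}$ is quasi-split, then $\mathrm N_{F'/F}P(F')\subset q(RH(F))$.*

*Proof.* A maximal torus of a Borel subgroup of $H_{F'}$ maps onto $P_{F'}$ with quasi-trivial kernel. Hence $q_{F'}$ has a homomorphic section $\psi$. Since $P$ is open in an affine space, Lemma 3.1 applies. It shows that the group $q(RH(F))$ contains the norms of all points of a dense open subset of $R_{F'/F}P$. These points generate $P(F')$. ∎

**Lemma 3.3.** *Let $E$ be a $p$-adic field or a global field of odd characteristic. Then $H(E)/\mathcal R=1$ for every quasi-trivial $E$-group $H$.*

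*Proof.* Passing to a minimal Levi subgroup, we may assume that $H^{\rm der}$ is anisotropic. Its factors are then of type $A$ [BT, Ha]. So $H^{\rm der}(E)/\mathcal R$ is a product of groups $SK_1$ and $SUK_1$ [CM]. These vanish by the theorems of Nakayama–Matsushima, Wang and Yanchevskiĭ.

It remains to show that $RH(E)$ maps onto $P(E)=\prod E_j^\times$. The group $H$ is quasi-split at almost all places of $E_j$. At the others it becomes quasi-split over every local extension of degree divisible by a suitable $m$. Choose a division algebra over $E_j$ whose local indices at these places are divisible by $m$. Its reduced norm is surjective, so $E_j^\times$ is generated by norms from its separable maximal subfields. These fields make $H$ quasi-split, by the Hasse principle [Ha] in the global case. Apply Corollary 3.2. ∎

### 3.2. Results over valued fields

Let $G_0$ be the simply connected Chevalley group with root system $\Phi$, and let $T_0$ be its split maximal torus.

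Let $F$ be a complete discretely valued field of characteristic $0$ with residue field $E$. Let $F'/F$ be a finite tame Galois extension with inertia group $\Gamma_0$. Suppose that $G$ is the twist of $G_0$ by a cocycle with values in $\mathrm{Aut}(G_0)(\mathcal O_{F'}^{\Gamma_0})$. The cyclic group $\Gamma_0$ then acts on $G_0$. Its fixed subgroup is connected reductive [Ste], and it descends to a reductive $\mathcal O_F$-group $Z$ with $Z_F\subset G$.

**Proposition 3.4.** *(i) $Z_E$ is the quotient of a quasi-trivial group by a central $\mathbf G_m$.*

*(ii) $G(F)=G(F)^+\cdot\bigl(G(F)\cap G_0(\mathcal O_{F'})\bigr)$.*

*(iii) If $E$ is as in Lemma 3.3 and $N\in E^\times$, then $G(F)/\mathcal R=1$.*

*Proof.* The group $G(F)\cap G_0(\mathcal O_{F'})$ is the stabilizer of a point of the building of $G$, and $Z_E$ is the corresponding reductive quotient [BT, Pr]. The group $G(F)^+$ is transitive on alcoves. Since $G$ is simply connected, the stabilizer of an alcove fixes it pointwise. This gives (ii).

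Over the strict Henselization $G$ is quasi-split. Choose there an alcove adjacent to our point. The coroots of the gradients of its simple affine roots generate the cocharacter lattice of a maximal split torus, with one relation whose coefficients are positive. Those whose walls contain the point are the simple coroots of $Z$. If $J$ is the set of the others, we obtain a Galois equivariant exact sequence
$$0\to\mathbb Z\to\mathbb Z[J]\to\pi_1(Z_E)\to0.$$
Pulling back the root datum of $Z_E$ along this surjection proves (i).

In case (iii), we have $Z(E)/\mathcal R=1$ by (i) and Lemma 3.3. Specialization gives an isomorphism $Z(F)/\mathcal R\cong Z(E)/\mathcal R$ [Če, Theorem 2.4]. Every element of $G(F)\cap G_0(\mathcal O_{F'})$ is the product of an element of $Z(\mathcal O_F)$ and an element congruent to $1$. The latter is an $N$-th power in $G(F)$ by Hensel's lemma. Now use (ii) and (2.1). ∎

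**Lemma 3.5.** *Let $(\mathcal V,\mathfrak m)$ be a Henselian valuation ring with fraction field $F$. Let $t\in T_0(F)$, and let $g\in G_0(\mathcal V)$ be congruent to $1$. Assume that $\Phi_t=\{\alpha:\alpha(t)\in1+\mathfrak m\}$ has at most two elements. Then $gt$ is $G_0(F)$-conjugate into the split subgroup $H\supset T_0$ with root system $\Phi_t$. If $\Phi_t=\emptyset$, then $gt$ is regular semisimple.*

*Proof.* For $\beta\notin\Phi_t$, put $c_\beta=1$ if $\beta(t)\in\mathcal V$, and $c_\beta=\beta(t)^{-1}$ otherwise. Consider the product of root elements $v=\prod x_\beta(c_\beta a_\beta)$ with unknowns $a_\beta$. Both $v$ and $tvt^{-1}$ are polynomial in the $a_\beta$ over $\mathcal V$.

Near $1$, the condition $vg(tvt^{-1})^{-1}\in H$ is the vanishing of the root coordinates indexed by $\beta\notin\Phi_t$. It holds modulo $\mathfrak m$ at $a=0$. The Jacobian matrix there is diagonal modulo $\mathfrak m$, with the units $c_\beta(1-\beta(t))$ as entries. By Hensel's lemma $vgtv^{-1}=ht$, where $h\in H(\mathcal V)$ is congruent to $1$. ∎

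Let $D$ be a central division algebra of degree $n$ prime to $p$ over a $p$-adic field $k'$. Then $D^\times$ is the semidirect product of the principal units and a group $W_D=\langle\omega\rangle\rtimes\langle\Pi\rangle$. Here $\omega$ is a root of unity of order prime to $p$, and $\Pi^n$ is a uniformizer of $k'$.

**Lemma 3.6.** *Let $F/k'$ be a complete real-valued field with finite residue field, containing no non-trivial tame extension of $k'$. Then $D\otimes F$ is a division algebra whose absolute value is the tensor norm. Its multiplicative group is generated by $W_D$, $F^\times$, and the principal units.*

*Proof.* The field $F$ has the same residue field as $k'$, so $F(\omega)/F$ is unramified of degree $n$. By Hensel's lemma, $|\Pi^n|$ is not an $\ell$-th power in $|F^\times|$ for any prime $\ell\ne p$. Hence the non-zero terms of a sum $\sum_{i<n}a_i\Pi^i$, with $a_i\in F(\omega)$, have distinct absolute values. All the claims follow. ∎

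## 4. Proof of the main result

### 4.1. Small elements and the skeleton

Let $G$ be as in Theorem 1.1. We first reduce its structure group to a finite one, as in [CGR].

Let $\Lambda_j\subset\mathrm{Aut}(G_0,T_0)$ be generated by $T_0^{\rm ad}[N^j]$, the Tits group, and the diagram automorphisms. A maximal torus of $G$ defines an $\mathrm{Aut}(G_0,T_0)$-torsor. The obstruction to reducing it to $\Lambda_1$ lies in $H^1$ of a torus whose splitting degree divides $N$. Passing to $\Lambda_2$ multiplies this obstruction by $N$, and so kills it.

Thus $G$ is the twist of $G_0$ by a cocycle
$$\Gamma=\mathrm{Gal}(L/K)\longrightarrow\mathrm{Aut}(G_0,T_0)(\mathcal O_{k_1}),$$
where $k_1\subset L$ is unramified over $k$, and $[L:k_1K]$ is prime to $p$. Put $Y=X_L$.

Fix strictly dominant cocharacters $\lambda_1,\dots,\lambda_r$ spanning $X_*(T_0)\otimes\mathbb Q$, and set
$$\theta(w)=\prod_j\lambda_j(1+c_jw).$$
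After enlarging $k_1$, we can choose $c_j\in\mathcal O_{k_1}^\times$ with distinct residues so that the following holds.

**(4.1)** *For every $w\ne0$ in a field of characteristic $p$ at which $\theta$ is defined, at most one pair of roots $\pm\alpha$ takes the value $1$ on $\theta(w)$.*

Indeed, for fixed $w\neq 0$, two non-proportional roots impose a condition of codimension $2$ on $(c_j)$. So a general choice works for all $w$.

A meromorphic section of $G$ is *small* at $x\in X$ if it lies in $G_0(\mathcal V_y)$ and is congruent to $1$, for one and hence every $y\in Y$ above $x$. This is an open condition on $x$. The sections that are small at $x$ form a group.

Choose a regular proper model $\mathcal X$ of $K$ on which the special fiber and the closures of the branch points of $L/K$ form a divisor with strict normal crossings. Multiplicities are arbitrary. Let $\Sigma\subset X$ be the associated finite graph. Its vertices are the branch points and the points given by the components of the special fiber. Its edges consist of the monomial valuations at the crossing points.

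After blowing up, we may assume that $\Sigma$ contains the image of a semistable skeleton of the curve over $\bar k$. Then each component $\Delta$ of $X\setminus\Sigma$ is a virtual open disc, that is, a form of an open disc over its field of constants $k_\Delta$.

Galois covers of a disc of degree prime to $p$ are geometrically trivial [Be, §6.3]. So each component of $Y$ above $\Delta$ is $\Delta\otimes_{k_\Delta}k'_\Delta$, for a tame extension $k'_\Delta/k_\Delta$. It follows that there are a $k_\Delta$-group $G_\Delta$ and a finite extension $K_\Delta\subset\mathcal M(\Delta)$ of $Kk_\Delta$ such that $G_{K_\Delta}=G_\Delta\otimes K_\Delta$.

Let $\Omega\subset X\setminus\Sigma$ be the open set of points that split completely in $Y$. It contains every $x\in\Delta$ such that $k'_\Delta$ embeds in $\mathcal H(x)$. Its components are trees, so it lifts to an open set $\widetilde\Omega\subset Y$ that maps isomorphically onto $\Omega$.

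**Proposition 4.1.** *If $g\in G(K)$ is small at the vertices of $\Sigma$, there is $h\in RG(K)$ such that $h^{-1}g$ is small on $\Sigma$.*

**Proposition 4.2.** *If $g\in G(K)$ is small on $\Sigma$, there are $j\ge0$ and $h\in RG(K)$ such that $h^{-1}g^{p^j}$ is small outside $\Omega$.*

**Proposition 4.3.** *If $g\in G(K)$ is small outside $\Omega$, then $g\in RG(K)$.*

*Proof of Theorem 1.1.* The completion of $K$ at a vertex is discretely valued. Its residue field is $p$-adic, or global of characteristic $p$. By Proposition 3.4(iii) and Theorem 2.4, each class in $G(K)/\mathcal R$ contains an element that is small at all vertices. By Propositions 4.1–4.3 the class is killed by a power of $p$. It is also killed by $N$, by (2.1). ∎

### 4.2. Edges: proof of Proposition 4.1

It suffices to treat one edge, using elements that are close to $1$ on the rest of $\Sigma$. Let $\mathfrak p\in\mathcal X$ be its crossing point, with local equations $x_1,x_2$. Let $K_{\mathfrak p}$ be the fraction field of the Henselization of $\mathcal O_{\mathcal X,\mathfrak p}$. Its elements are meromorphic functions near the open edge.

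Let $K^t_{\mathfrak p}$ be obtained by adjoining all roots of $1,x_1,x_2$ of order prime to $p$, and let $\Gamma_{\mathfrak p}$ be its Galois group. It contains the maximal tame extension $k^t$ of $k$. It also contains $L$, by Abhyankar's lemma. Each point of the open edge extends uniquely to $K_{\mathfrak p}^t$. Consequently, if $x$ is a point of type 3 on the edge, $\mathcal H(x)$ satisfies the hypothesis of Lemma 3.6 over $k'=k^t\cap K_{\mathfrak p}$.

Choose closed intervals $I'\subset I$ in the open edge, with $I'$ in the interior of $I$, such that $g$ is small on the edge outside the interior of $I'$. Let $\mathcal C$ be the completion of $K$ for the supremum norm on $I$. It contains $K_{\mathfrak p}$. Its elements are determined by their values in the fields $\mathcal H(x)$, $x\in I$, and are invertible if they vanish nowhere.

**Lemma 4.4.** *Let $B\subset\mathbb P^1_{K_{\mathfrak p}}$ be open, let $a,b\in B(K_{\mathfrak p})$, and let $J\subset I$ be a subinterval. There is $\chi\in B(\mathcal C)$ equal to $a$ on the left of $J$ and to $b$ on its right. If $\{a,b\}=\{0,1\}$, one can take $|\chi|\le1$.*

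We call $\chi$ a *transition* from $a$ to $b$ across $J$.

*Proof.* Suppose that elements of $\mathcal C$ are prescribed on two disjoint closed sets, and have absolute value $<\varepsilon$ there. Multiplying by functions from Lemma 2.2 and adding, we approximate the prescription arbitrarily well by an element of norm $<\varepsilon$. Repeating this with the error and summing realizes the prescription exactly.

We may assume $a=0$ and $b=1$. Take $\chi_n$ from Lemma 2.2, with $|\chi_n|\le1$ on $I$, tending to $0$ and to $1$ on neighbourhoods of the two sides of $J$. For large $n$ it lies in $B(K_{\mathfrak p})$. Correct it as above, inside these neighbourhoods only. The result still takes values in $B$, because all values close enough to $0$ or $1$ do. ∎

A section $e\in G(\mathcal C)$ has *compact support* if it equals $1$ near the ends of $I$. Let $\mathcal E$ be the group of compactly supported sections $e$ for which some sequence in $RG(K)$ tends uniformly to $e$ on $I$ and to $1$ on $\Sigma\setminus I$. We must find $e\in\mathcal E$ such that $e^{-1}g$ is small on $I$.

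**Lemma 4.5.** *Let $U\subset\mathbb A^n_{K_{\mathfrak p}}$ be open, and let $\psi:U\to G$ be a morphism with $\psi(z_0)=1$ at a rational point $z_0$. If $z\in U(\mathcal C)$ equals $z_0$ near the ends of $I$, then $\psi(z)\in\mathcal E$.*

*Proof.* We may assume $z_0=0$. Since $G$ is affine, we may also assume that $U$ is the complement of a hypersurface. The data are defined over a finite extension $K'\subset K_{\mathfrak p}$ of $K$, and $I$ has a distinguished lift $\tilde I\subset X_{K'}$.

Choose a generator $c$ of $K'$ that is very close to $0$ on $\tilde I$ and has $|c|\ge1$ at the other points above $I$. Then the map $\Psi$ of Lemma 3.1 is regular at $(z(x),0,\dots,0)$ for all $x\in I$. By Lemma 2.2 there are $z_m\in (K')^n$ tending uniformly to $z$ on $\tilde I$, and strongly to $0$ on the rest of the preimage of $\Sigma$. The elements $\Psi(z_m)\in RG(K)$ form the required sequence. ∎

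A *loop* in a group is a rational map from $\mathbb P^1$ that is regular at $0$ and $\infty$, with value $1$ at both points.

**Lemma 4.6.** *Let $H$ be a quasi-trivial $k'$-group that is split by a tame extension and has Weyl group of order prime to $p$. Fix a homomorphism $H_{K_{\mathfrak p}}\to G_{K_{\mathfrak p}}$. Let $\zeta$ be a loop in $H$ over $k'$, regular on an open set $B\ni0,\infty$. Across any subinterval there is a transition $\chi\in B(\mathcal C)$ from $\infty$ to $0$ such that $\zeta(\chi)$ maps into $\mathcal E$.*

*Proof.* Call a loop *good* if, after shrinking $B$, the conclusion holds for every transition. Good loops form a group. It is enough to show that $\zeta$ becomes good after a substitution $s\mapsto s^a/\pi^b$ with $a>0$.

By Lemma 4.5, the image of a loop in an open subset of an affine space is good. Decomposing $\zeta$ in the big cell of a minimal parabolic subgroup, we may therefore assume that $H^{\rm der}$ is anisotropic. Then
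$$H^{\rm der}=\prod R_{k_i/k'}\mathrm{SL}_1(D_i),$$
with $k_i/k'$ tame and $\deg D_i$ prime to $p$.

*Step 1: the toral part.* Write $H/H^{\rm der}=\prod R_{l_j/k'}\mathbf G_m$. Let $f_j\in l_j(s)$ be the components of the image of $\zeta$. Take division algebras $A_j$ over $l_j$ of a sufficiently divisible degree $m$. The Brauer group of a $p$-adic field is $\mathbb Q/\mathbb Z$, so every field that splits $A_j$ makes $H$ quasi-split.

Choose $b$ such that $|\pi^b\vartheta|\ne1$ for all zeros and poles $\vartheta$ of the $f_j$, and then choose $a$ sufficiently divisible. After the substitution, every zero or pole $\vartheta$ of $f_j$ has ramification index over $l_j$ divisible by $m$. Hence $l_j(\vartheta)$ is a maximal subfield of a matrix algebra over $A_j$. We have
$$f_j(s)=\prod_\vartheta\mathrm N_{l_j(\vartheta)/l_j}\Bigl(\frac{1-s/\vartheta}{1-s}\Bigr)^{n_\vartheta}.$$
Thus $f_j=\mathrm{Nrd}(d_j)$, where $d_j$ is a rational map to some $\mathrm{GL}_r(A_j)$, regular at $0$ and $\infty$, with $d_j(0)=1$. The element $d_j(\infty)$ is $\mathcal R$-trivial in $\mathrm{SL}_r(A_j)$, so we can arrange that $d_j$ is a loop.

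Apply Corollary 3.2 to the maximal subfield generated by the generic element of $M_r(A_j)$. We get a rational $k'$-map $\rho_j:M_r(A_j)\dashrightarrow H$ lifting the reduced norm. After replacing $\rho_j(d)$ by $\rho_j(d_0)^{-1}\rho_j(d_0d)$ for a general $d_0$, it is regular at $1$ with value $1$. The loops $\rho_j(d_j)$ are good. Dividing by them, we reduce to a loop in $R_{k_i/k'}\mathrm{SL}_1(D)$, where $D=D_i$ has degree $n$.

*Step 2: the semisimple part.* Let $\mathcal O$ be the semilocal ring of $\mathbb P^1_{k'}$ at $0,\infty$. Tame symbols map onto $K_1(D)^2$, so $K_1(D\otimes\mathcal O)$ injects into $K_1(D(s))$. Also $SK_1(D(s))=SK_1(D)=1$. Hence $\zeta$ is a product of commutators in $(D\otimes\mathcal O)^\times$ [Va].

Let $\mathcal D$ be the group of units of $D\otimes_{k'}\mathcal C$ that are constant, with value in $D^\times$, near each end of $I$. Let $\mathcal D_c$ be the subgroup of compactly supported units, and let $\mathcal D_1$ be defined by $\|d-1\|<1$. Lemma 3.6, applied at the dense set of points of type 3, shows that $\mathcal D_1$ is normal. By Lemma 4.4,
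$$\mathcal D/\mathcal D_c\mathcal D_1=W_D\times W_D.$$
For any transition $\chi$ in a small enough $B$, we have $\zeta(\chi)\in\mathcal D_c\cap[\mathcal D,\mathcal D]$.

The group $H_2(W_D,\mathbb Z)=\langle\omega\rangle^\Pi$ is generated by the class of a commuting pair $(\Pi,c)$ with $c$ central in $D$. By the Künneth formula, $H_2(W_D\times W_D,\mathbb Z)$ is generated by such pairs in each factor, and by the pairs $((a,1),(1,b))$. All of them lift to commuting pairs in $\mathcal D$. In the first case lift $c$ to a central section. In the second case use lifts with disjoint supports. The five-term homology sequence now gives
$$\zeta(\chi)=y\prod[a_\nu,b_\nu],\qquad y\in\mathcal D_1,\quad a_\nu\in\mathcal D_c,\quad b_\nu\in\mathcal D.$$

We can change $b_\nu$ outside the support of $a_\nu$ so that it too has compact support. Then $[a_\nu,b_\nu]$ maps into $\mathcal E$ by Lemma 4.5. The element $y$ has compact support and reduced norm $1$. Hence $y=y_1^n/\mathrm{Nrd}(y_1)$, where $y_1=y^{1/n}$ is given by the binomial series. So Lemma 4.5 applies to $y$ as well. ∎

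We now pass from constant groups to loop groups. Let $u$ be a Laurent monomial in $x_1,x_2$ such that $|u|$ increases strictly along $I$. The field $K_{\mathfrak p}^t$ is generated over $K_{\mathfrak p}$ by
$$F_u^t=k^t(u^{1/n}:p\nmid n).$$
Hence $G$ descends to $F_u=K_{\mathfrak p}\cap F_u^t$. For suitable $v=u^{1/n}$ and a finite extension $k_2\subset k^t$ of $k$, the group $G(F_u)$ consists of the $\Gamma_{\mathfrak p}$-invariant elements of $G_0(k_2(v))$. We call such an element a *$u$-loop* if it is a loop in the variable $v$.

The group $\Gamma_{\mathfrak p}$ multiplies $v$ by roots of unity. So for $\gamma\in G(F_u)$, the formula $w\mapsto\gamma(vw)$ defines a rational $F_u$-map $\mathbb P^1\dashrightarrow G$.

**Lemma 4.7.** *For every $u$-loop $\gamma$ there is $w\in\mathbb P^1(\mathcal C)$ such that $\gamma(vw)\in\mathcal E$, with $w=1$ on $I'$, $|w|\le1$ on the left of $I'$, and $|w|\ge1$ on its right.*

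*Proof.* The group $G$ has good reduction at each pole $Q$ of $\gamma$ on the curve of $F_u$. By Proposition 3.4(ii), there is $e_Q(\tau)\in G(\widehat F_{u,Q}[\tau])$ with $e_Q(0)=1$ and $e_Q(1)\in\gamma\,G(\widehat{\mathcal O}_Q)$. Modify the trivial torsor at the points $Q$ by these elements. We obtain an equivariant $G_0$-torsor on $\mathbb P^1_v\times\mathbb A^1_\tau$. It has the section $1$ at $\tau=0$ and the section $\gamma$ at $\tau=1$.

Put $\tau=s/(1+s)$. By Lemma 2.1, over an open set $B\ni0,\infty$ there is a unique section $\eta(s,v)$ with $\eta(s,0)=1$. It is invariant by uniqueness, and it is regular away from the poles of $\gamma$. Moreover,
$$\eta(0,v)=1,\qquad\eta(\infty,v)=\gamma(v).$$

The value $\zeta(s)=\eta(s,\infty)$ is a loop in the constant $k'$-subgroup $Z$ of $G$ fixed by inertia at $v=\infty$. By Proposition 3.4(i) and Hilbert's Theorem 90, it lifts to a loop in a group as in Lemma 4.6.

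Using transitions across six successive subintervals, construct a section $(s,w)$ over $I$ that passes through the values
$$(0,1),\ (0,0),\ (\infty,0),\ (\infty,1),\ (\infty,\infty),\ (0,\infty),\ (0,1).$$
We require that it equal $(\infty,1)$ on $I'$, that $|w|\le1$ during the third transition, and that $|w|\ge1$ during the fourth. For the fifth transition take the $\chi$ provided by Lemma 4.6.

By Lemma 4.5, $\eta(s,vw)\in\mathcal E$. This section is the product of $\gamma(vw')$ and $\zeta(\chi)$, where $w'$ performs only the third and fourth transitions. Since $\zeta(\chi)\in\mathcal E$, the section $w'$ is as required. ∎

*Proof of Proposition 4.1.* It remains to express $g$ through $u$-loops. When $p$ divides the multiplicities at $\mathfrak p$, several monomials $u$ are needed.

*Step 1: the anisotropic part.* Let $\Gamma_0\subset\Gamma_{\mathfrak p}$ be the subgroup fixing the maximal unramified extension $k^{ur}$. The group $H=(G_0^{\Gamma_0})^\circ$ descends to a quasi-split reductive group over the ring of integers $\mathcal O'$ of $k^{ur}\cap K_{\mathfrak p}$. Let $S\subset H$ be a maximal split torus, and let $\lambda$ be a general cocharacter of $S$.

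These data define a Levi subgroup $M=\mathrm{Cent}_G(S)$ and unipotent radicals $U_\pm$. All are defined over every $F_u$, with integral structures coming from $G_0$. Put $\bar M=M/S$, and let $\bar M_0$ be the corresponding group over $\mathcal O_{k^{ur}}$. Then $\bar H=(\bar M_0^{\Gamma_0})^\circ$ is an anisotropic $\mathcal O'$-torus.

Since $g$ is small somewhere, it lies in the big cell over $K_{\mathfrak p}$. Write $g=u_-u_+m$ with $u_\pm\in U_\pm$ and $m\in M$. The three factors are small outside the interior of $I'$. The maps $\tau\mapsto\lambda(\tau)^{\pm1}u_\pm\lambda(\tau)^{\mp1}$ are polynomial and equal $1$ at $\tau=0$. Substitute a section with $|\tau|\le1$ that equals $1$ on $I'$ and $0$ near the ends of $I$. By Lemma 4.5 we obtain elements of $\mathcal E$ that equal $u_\pm$ on $I'$ and are small elsewhere. So it suffices to treat $m$.

Let $\bar m$ be the image of $m$ in $\bar M$. We claim that $\bar m$ is integral on $I$. By continuity it suffices to check points of type 3, where the residue field of $K_{\mathfrak p}^t$ is $\bar{\mathbb F}_p$.

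If $\bar m$ were not integral at such a point, its Cartan decomposition would determine a $\Gamma_{\mathfrak p}$-stable parabolic subgroup of the special fiber of $\bar M_0$, together with a non-zero invariant real cocharacter of the center of its reductive quotient. This parabolic subgroup has a stable Levi subgroup, because $\Gamma_0$ acts through a group of order prime to $p$, and by Lang's theorem. This contradicts the anisotropy of $\bar H$.

*Step 2: lifting reductions.* At a point $y\in I$ of type 2, the residue field of $K^t_{\mathfrak p}$ is $\bar{\mathbb F}_p(s_y^{1/n}:p\nmid n)$. Here $s_y$ is the primitive increasing monomial with $|s_y(y)|=1$. A *move at $y$* is a $\Gamma_{\mathfrak p}$-invariant point of $\bar M_0$ over this field that is regular at $s_y=0,\infty$. A *chain* is a finite sequence of moves at successive interior points of $I'$, whose end values match consecutively, and which starts and ends with $1$.

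The dominant monomials of the coordinates of $\bar m$ change at only finitely many points. So the reductions of $\bar m$ form a chain, and they are constant between its points.

*Claim. If all moves of a chain are defined over the residue fields of $F_u^t$, then the chain is the reduction of the image in $\bar M$ of some $e\in\mathcal E\cap M(\mathcal C)$.*

Let $\mu$ be a move at $y$, normalized by left translation so that $\mu(0)=1$. It is a rational function of $\sigma^{1/n}$, where $\sigma=u^a\pi^b$ is a unit at $y$ and $a>0$. Let $\Gamma_y$ be the subgroup fixing $\mathcal O_{k^{ur}}[\sigma^{1/n}]$. Then $\mu$ takes values in the reductive group $(\bar M_0^{\Gamma_y})^\circ$. The quotient $\Gamma_{\mathfrak p}/\Gamma_y$ acts freely on $\mathbf G_m$, so this group descends to the quotient curve.

Lift the poles of $\mu$ to étale divisors on that curve. The formal expansions of $\mu$ at its poles lift too, by the Cartan decomposition, since integral points and split cocharacters lift. Glue a torsor from these lifts and apply Lemma 2.1. We get $\gamma_y\in\bar M(F_u)$ that reduces to $\mu$, is integral away from the lifted poles, and satisfies $\gamma_y(0)=1$. Its reduction is $1$ where $|\sigma|<1$, and is $\mu(\infty)$ where $|\sigma|>1$.

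The ordered product $\bar\gamma$ of the $\gamma_y$ realizes the chain. Its value $\bar\gamma(\infty)$ is an element of $\bar H(\mathcal O')$ congruent to $1$. By Hensel's lemma it equals $q(1+z)$ with $|z|<1$, where $q$ is a smooth surjection onto $\bar H$ from a quasi-trivial $\mathcal O'$-torus. Divide $\bar\gamma$ by $q(1+z\sigma/(1+\sigma))$, for one of the above $\sigma$. It becomes a loop with the same reductions on $I$. It is small wherever $|u|$ lies outside the interior of its range on $I'$.

By Hilbert's Theorem 90 and weak approximation for $S$, this loop lifts to a $u$-loop in $M$. Lemma 4.7 now proves the claim.

*Step 3: arbitrary chains.* Fix one $u$. At each $y$, the residue field of $F_u^t$ is generated by the prime-to-$p$ roots of $s_y^{p^j}$, for some $j$. Replace each move $\mu(s_y^{1/n})$ of $\bar m$ by $\mu(s_y^{p^J/n})$, where $J\ge j$ and $p^J\equiv1\pmod n$. This is again a move, with the same end values. The claim realizes the new chain by an element $e_0$.

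The image of $e_0^{-1}m$ in $\bar M$ has reduction $1$ outside finitely many points $y$. At each of them it has a move from $1$ to $1$. The claim applies to this single move with $u=s_y$. Altogether we obtain $e\in\mathcal E\cap M(\mathcal C)$ such that $e^{-1}m$ has small image in $\bar M$.

Averaging over a subgroup of $\mathrm{Aut}(\Phi)$ gives a homomorphism $M\to S$ whose restriction to $S$ is a power prime to $p$. Thus $M\to\bar M\times S$ is an isogeny of degree prime to $p$, and small sections lift uniquely to small sections. Hence $e^{-1}m=t\,m_1$, with $m_1$ small and $t\in S(\mathcal C)$ small near the ends of $I$.

Finally, take $\chi$ with $|\chi|\le1$, equal to $0$ near the ends and to $1$ wherever $t$ is not small. The section $1+\chi(t-1)$, formed coordinatewise, lies in $\mathcal E$ by Lemma 4.5. It differs from $t$ by a small section. ∎

### 4.3. Discs: proof of Proposition 4.2

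The set where $g$ is not small is compact, so it meets only finitely many components $\Delta$ of $X\setminus\Sigma$. Fix one of them.

Wild inertia has a complement in the absolute Galois group of $k_\Delta$, and tame forms of an open disc are trivial [Du]. Hence $\Delta$ becomes a disc over a totally ramified extension $k^*/k_\Delta$ of $p$-power degree. Choose a closed virtual disc $\Delta'\subset\Delta$ that becomes a closed disc over $k^*$, has a boundary point $x$ of type 3, and contains in its interior all points of $\Delta$ where $g$ is not small. The field $\mathcal H(x)$ satisfies the hypothesis of Lemma 3.6 over $k_\Delta$.

**Lemma 4.8.** *Let $D$ be a division algebra over $k_\Delta$ of degree $n$ prime to $p$. Then $SK_1(D\otimes\mathcal M(\Delta'))=1$.*

*Proof.* This group is killed by $n$. By a transfer argument we may extend scalars to $k^*$, and so assume that $\Delta'$ is a disc centered at $0$. By the localization sequence, an element of $SK_1$ comes from $K_1(D\otimes\mathcal O(\Delta'))$.

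The ring $D\otimes\mathcal O(\Delta')$ is Euclidean by Weierstrass division, so its $K_1$ is generated by units. A unit has the form $d(1+a)$, where $d\in D^\times$, $\|a\|<1$ and $a(0)=0$. If its reduced norm is $1$, the same is true of both factors. The first factor is trivial because $SK_1(D)=1$. The second is the $n$-th power of an element of reduced norm $1$. ∎

Call a rational map $\gamma(\tau)$ to $G$ *safe* if $\gamma(0)=1$ and $\gamma$ is regular with small values on the whole closed unit disc over $\mathcal H(x)$.

**Lemma 4.9.** *For all large $j$ there is a safe $\gamma\in G(K_\Delta(\tau))$ such that $\gamma(1)^{-1}g^{p^j}$ is small on $\Delta'$.*

*Proof.* An absolutely almost simple simply connected group over a $p$-adic field is either $\mathrm{SL}_m(D)$ or a rational variety [CP]. In both cases, a neighbourhood of $1$ in $G_\Delta$ is isomorphic to a neighbourhood of $(0,1)$ in $\mathbb A^d\times\mathrm{SL}_1(D)$. In the first case we use the Gauss decomposition, and in the second we put $D=k_\Delta$. For large $j$, the element $g^{p^j}$ corresponds to a pair $(z,g_1)$ that is very close to $(0,1)$ at $x$.

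By Lemma 4.8, $g_1=\prod[a_i,b_i]$ in $D\otimes\mathcal M(\Delta')$. By Lemma 3.6, after multiplying the entries by central elements, we have
$$a_i=d_i(1+a_i'),\qquad b_i=d_i'(1+b_i'),$$
where $d_i,d_i'\in W_D$ and $|a_i'(x)|,|b_i'(x)|<1$. The product $\prod[d_i,d_i']\in W_D$ is a principal unit, so it equals $1$. Thus
$$\tau\longmapsto\Bigl(\tau z,\ \prod\bigl[d_i(1+\tau a_i'),\,d_i'(1+\tau b_i')\bigr]\Bigr)$$
joins $1$ to $g^{p^j}$.

In the rational case this map is safe. In the case of $\mathrm{SL}_m(D)$, its values on the unit disc satisfy $\|\gamma(\tau)-1\|\le\rho$ for some $\rho<1$, so its high $p$-th powers are safe. Replacing the map by such a power only increases $j$. Finally, use Runge's theorem to replace $z,a_i',b_i'$ by close approximations defined over $K_\Delta$. ∎

*Proof of Proposition 4.2.* Take one $j$ that works for all the discs. For a given $\Delta$, apply Lemma 3.1 to $\gamma$ and $K_\Delta/K$, choosing $c$ so that $|c/(c-c_i)|\le1$ at $x$. By compactness of the unit disc, there are $\varepsilon>0$ and a neighbourhood $A$ of $x$ over which $\Psi(\tau_1,\dots,\tau_d)$ is small whenever $|\tau_1|\le1$ and $|\tau_i|<\varepsilon$ for $i>1$. We may assume that $g$ is small on $A$.

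Choose a closed virtual disc $\Delta_0$ and an open one $\Delta_1$ such that $\Delta_0\subset\Delta'\subset\Delta_1\subset\Delta$ and $\Delta_1\setminus\Delta_0\subset A$. They have distinguished lifts to $X_{K_\Delta}$. Apply Lemma 2.2 to the lift of $\Delta_0$, the complement of the lift of $\Delta_1$, and the extension $k'_\Delta/k_\Delta$. The elements $h_{\Delta,n}=\Psi(\chi_n)\in RG(K)$ have these properties:

* they tend strongly to $\gamma(1)$ on $\Delta_0$;
* they tend strongly to $1$ outside $\Delta_1$;
* for large $n$, they are small on $\Delta_1\setminus(\Delta_0\cup\Omega)$.

Take $h=\prod_\Delta h_{\Delta,n}$ with $n$ large. ∎

### 4.4. The split locus: proof of Proposition 4.3

We multiply $g$ by an element that is very hyperbolic wherever $g$ is not small.

Choose a non-empty affinoid domain $A\subset\widetilde\Omega$ containing all points of $\widetilde\Omega$ where $g$ is not small. Since $g$ is small somewhere, it has a Gauss decomposition $g=u_-t\,u_+$ in $G_0(L)$. Choose a small function $f\in\mathcal O(A)$, not identically zero on any component, whose products with the root coordinates of $u_\pm$ and with all $\alpha(t)$, $\alpha\in\Phi$, are small on $A$.

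Let $a$ be a large integer. By Runge's theorem there is $w\in L$ such that $wf^a-1$ is small on $A$ and $w$ is small on $Y\setminus\widetilde\Omega$. Let $h$ be the product of the conjugates of $\theta(w)$ under the twisted action of $\Gamma$. The cocycle normalizes $T_0$, so $h$ lies in $G(K)$. It comes from the quasi-trivial torus $R_{L/K}T_0$, hence $h\in RG(K)$.

Outside $\Omega$ the element $h$ is small. On $\widetilde\Omega$ it is the product of $\theta(w)$ and a small element of $T_0$. Now examine $gh$ at a point $y\in\widetilde\Omega$.

*Case 1: $y\in A$.* The element $gh$ is conjugate to $u_+(hu_-h^{-1})\,ht$. Conjugate further by $(2\rho^\vee)(f)$, where $2\rho^\vee$ is the sum of the positive coroots. This makes the first factor small. For a positive root $\alpha$, the function $\alpha(h)^{-1}$ is divisible by $f^a$ in $\mathcal V_y$. Since $a$ is large, the second factor is also small after the conjugation, and no $\alpha(ht)$ is a unit. By Lemma 3.5, $gh$ is conjugate to a regular element of $T_0(\mathcal M_y)$.

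In particular, $gh$ is regular semisimple. Let $T\subset G$ be the maximal $K$-torus containing it.

*Case 2: $y\notin A$, and $w$ is not small at $y$.* Here $g$ is small. If $w\notin\mathcal V_y$, or if some $1+c_jw$ is small, then no $\alpha(h)$ is a unit. Otherwise (4.1) applies. In either case, Lemma 3.5 conjugates $gh$ into a split subgroup of semisimple rank at most $1$.

At all remaining points $gh$ is small. We conclude that at each $x\in X$, either $gh$ is small, or $T$ is split by an extension of $\mathcal M_x$ of degree at most $2$.

Take a flasque resolution $1\to T'\to P\xrightarrow qT\to1$, and a homomorphism $r:T\to P$ with $qr(t)=t^N$. On the open set where $gh$ is small, it has a unique $N$-th root in $T$ on which all characters are congruent to $1$. Applying $r$ to this root lifts $gh$ to $P$ on the whole of that set. By §2.1, every other point has a neighbourhood on which $gh$ lifts to $P$ and on which $T$ is split by an extension of degree at most $2$.

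Let $P'\to T'$ be the surjection in a flasque resolution of $T'$. Apply Theorem 2.3 to $P'$ and this open cover. We get lifts $y_i\in P(\mathcal M(U_i))$ of $gh$. At an overlap point $x$, the quotient of the two lifts lies in $T'(\mathcal H(x))$. Either it equals $1$, or $T'$ is split by an extension of $\mathcal H(x)$ of degree at most $2$. In both cases it comes from $P'(\mathcal H(x))$.

By Theorem 2.3 we can therefore modify the $y_i$ by sections of $T'$ so that they agree. They glue to $y\in P(K)$ with $q(y)=gh$. Hence $gh\in RT(K)$, and $g\in RG(K)$. ∎

## 5. Application to non-stable $K_1$-functors and reductive groups

*Proof of Theorem 1.2.* By [Gi09, Théorème 7.2] and Theorem 1.1, we have $K_1^G(K)=G(K)/\mathcal R=1$. The group $G(K)^+$ is simple modulo its center by [Ti]. ∎

*Proof of Theorem 1.3.* The simply connected cover $H^{\rm sc}$ of $H^{\rm der}$ is a product of Weil restrictions of groups to which Theorem 1.1 applies. Hence $H^{\rm sc}(K)/\mathcal R=1$. The commutator morphism $H\times H\to H$ factors through $H^{\rm sc}$. Therefore every commutator in $H(K)$ is $\mathcal R$-trivial. ∎
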